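\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{noitemsep}

\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\F}{\mathrm{F}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Escr}{\mathcal{E}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\Nscr}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\iso}{\cong}
\newcommand{\we}{\simeq}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
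\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}

\title{Periodicity in the $\K$-theory of finite chain rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a periodicity theorem for the algebraic $\K$-groups of $\bZ/p^n$ and of every other finite
chain ring $R$. For each $k$ there is an explicit power $P$ of $p$ such that, from an explicit degree on,
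$\K_{2(i+P)-1}(R)/p^k$ is the direct sum of $\K_{2i-1}(R)/p^k$ and a finite group depending only on $i$
modulo $P$. Thus a finite computation determines the groups $\K_*(R)/p^k$ in all degrees. It follows that
$\K$-theory with $\bZ/p^k$-coefficients has a rational Poincar\'e series and that the orders of the cyclic
summands of the $\K$-groups obey a limit law. The proof constructs an analogue of the Eisenbud operator on
prismatic cohomology relative to $\delta$-rings.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite chain ring is a ring of the form $R=\Oscr_K/\varpi^n$, where $K$ is a finite extension of $\bQ_p$
with uniformizer $\varpi$, ramification index $e$, and residue field $\bF_q$ of order $q=p^f$. The basic
example is $\bZ/p^n$. The groups $\K_r(R)$ are finite for $r>0$, and the problem of computing them was
posed by Swan in 1972~\cite[Prob.~20]{gersten}. The following is known.
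\begin{enumerate}
\item[(a)] Away from $p$ they agree with the $\K$-groups of $\bF_q$, computed by Quillen~\cite{quillen}.
\item[(b)] If $n\leq e$, then $R\iso\bF_q[z]/z^n$, and all the groups were computed by Hesselholt and
Madsen~\cite{hm}.
\item[(c)] For $i\geq 1$, the syntomic complex $\bZ_p(i)(R)$ of~\cite{bms2} has cohomology only in degrees
$1$ and $2$, and its $\H^1$ is the $p$-primary part of $\K_{2i-1}(R)$. Antieau, Krause, and Nikolaus use this to
give an algorithm which computes any one $\K$-group of $R$~\cite[Sec.~1.1 and Thm.~1.1]{akn-kzpn}.
\item[(d)] For $i$ beyond an explicit bound, $\K_{2i-2}(R)=0$ and the $p$-primary part of $\K_{2i-1}(R)$ has
order $q^{(n-1)i}$~\cite[Thm.~1.4 and Cor.~1.6]{akn-kzpn}. The order formula extends work of
Angeltveit~\cite{angeltveit}.
\end{enumerate}
By (c) and (d), a finite computation gives the \emph{orders} of the $\K$-groups of $R$ in all degrees. It
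does not give their \emph{structure}, which was left open in~\cite[Sec.~3.1]{akn-announcement} already for $\bZ/4$.
The purpose of this paper is to show that the structure modulo any fixed power of $p$ is also determined, in
all degrees, by a finite computation.

\subsection{Results}

Write $W=\bW(\bF_q)$ for the Witt vectors of the residue field. Our main theorem holds at every prime and
for arbitrary ramification.

\begin{theorem}[Periodicity]\label{thm:main}
Let $R=\Oscr_K/\varpi^n$, let $k\geq1$, and set
\[
P=p^{\,k+\lfloor n/e\rfloor+\lceil\log_pn\rceil+2}.
\]
There are finite abelian groups $\Gamma_i$, depending on $i$ only through its class modulo $P$, with the
following properties.
\begin{enumerate}
\setlength\itemsep{.6em}
\item[{\em (1)}] {\em Periodicity:} for every $i\geq(k+3)P$ there is an isomorphism
\[
\K_{2(i+P)-1}(R)/p^k\;\iso\;\K_{2i-1}(R)/p^k\;\oplus\;\Gamma_i.
\]
\item[{\em (2)}] {\em The increment:} let $\nabla_0,\nabla_1$ be the square matrices over $W/p^k$ attached to
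$i$ in Construction~\ref{const:pencil}. If $\nabla_0+X\nabla_1$ has elementary divisors $p^{a_l}$, with
$0\leq a_l\leq k$, over the Laurent series ring $(W/p^k)(\!(X)\!)$, then
$\Gamma_i\iso\bigoplus_l(W/p^{a_l})^{\oplus(p-1)}$.
\item[{\em (3)}] {\em Non-triviality:} if $n\geq2$, then $\dim_{\bF_p}\Gamma_i/p\geq f(p-1)P/p^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Finite determination]\label{cor:finite}
There is an algorithm which, given $R$ and $k$, terminates with a formula for the groups $\K_r(R)/p^k$
valid for all $r\geq0$. Among the odd groups it needs to compute only $\K_{2i-1}(R)$ for $i<(k+5)P$.
\end{corollary}

\begin{corollary}[Rationality]\label{cor:rational}
The series $\sum_{r\geq0}\log_p|\K_r(R;\bZ/p^k)|\,t^r$ is a polynomial divided by $(1-t^{2P})^2$. If
$n\geq2$, its pole at $t=1$ has order exactly $2$.
\end{corollary}

\begin{example}
The period is optimal up to a factor independent of $k$, at least for some rings. If $p$ is odd and
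$R=\bF_p[z]/z^2$, then by~\cite{hm} the length of $\K_{2i-1}(R)/p^k$ is the number of odd integers in $[1,2i]$
not divisible by $p^k$. This is a linear function of $i$ plus a function of exact period $p^k$.
\end{example}

\begin{warning}
Theorem~\ref{thm:main} is not a closed formula for the integral $\K$-groups. It treats one modulus $p^k$ at a
time, in a range of degrees which depends on $k$. In a given weight $i$ it does not distinguish
between cyclic summands whose orders are comparable to $i$ or larger.
\end{warning}

\subsection{Construction}

Homological algebra over a hypersurface ring such as $R$ is governed by the degree two operator of
Gulliksen~\cite{gulliksen} and Eisenbud~\cite{eisenbud}. On Hochschild homology over $\Oscr_K$ this operator
is differentiation in a divided power algebra. We show that a high power of it lifts to an operator $X$ on
$\Prism_{R/A}/p^k$, where $A=W\llbracket z\rrbracket$.

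To pass to the absolute theory we use prismatic cohomology relative to the $\delta$-rings
$W\llbracket z_0,\ldots,z_m\rrbracket$, developed in~\cite{akn-delta} following the descent method of Liu and
Wang~\cite{liu-wang}. The operator $X$ respects the descent datum. As a result, the invariants in
$\Prism_{R/A}\{i\}/p^k$ are the finitely supported solutions of a linear recurrence
$\nabla_0\xi_b+\nabla_1\xi_{b+1}=0$ with constant coefficients, and $X$ is the shift.

The operator does not act on the syntomic complexes. It does give a map from $\N^{\geq i+P}/p^k$ to
$\N^{\geq i}/p^k$, but the canonical map intertwines this with $X$ while the divided Frobenius intertwines it with
$X^p$. This mismatch produces the summand $\Gamma_i$. We express the order of $\K_{2i-1}(R)[p^k]$ as a
Fredholm index and show that replacing $i$ by $i+P$ multiplies it by the index of $X^{p-1}$.

\subsection{Applications}

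Let $m_j(i)$ be the multiplicity of $\bZ/p^j$ as a direct summand of $\K_{2i-1}(R)$, and let
$m(i)=\sum_{j\geq 1}m_j(i)$ be the $p$-rank.

\begin{theorem}[Limit law]\label{thm:limit}
Suppose that $n\geq2$. There are locally constant functions $\mu,\mu_1,\mu_2,\ldots\colon\bZ_p\to\bQ_{\geq0}$
such that $m(i)-\mu(i)i$ and each $m_j(i)-\mu_j(i)i$ are eventually periodic in $i$. They satisfy
\[
\sum_{j\geq1}\mu_j=\mu\geq\frac{f(p-1)}{p^2}.
\]
In particular, if $i\to\infty$ while $i\to\alpha$ in $\bZ_p$, then the order of a uniformly chosen summand in a
cyclic decomposition of the $p$-primary part of $\K_{2i-1}(R)$ converges in distribution. The limit gives $p^j$ the
rational probability $\mu_j(\alpha)/\mu(\alpha)$.
\end{theorem}

\begin{example}
In the table for $\bZ/4$ in~\cite[Fig.~1]{akn-announcement}, which covers $i\leq16$, one finds $m(i)=i/2$ for
$i\equiv0$ and $m(i)=(i+2)/4$ for $i\equiv2$ modulo $4$. These weights lie below our threshold, but they already
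show a slope which varies with the residue class. The second slope equals the lower bound in
Theorem~\ref{thm:limit}.
\end{example}

The closest earlier result valid in all weights is due to Hahn, Levy, and Senger~\cite{hls}, who compute the syntomic
cohomology of $\bZ/p^n$ modulo $(p,v_1^{p^{n-2}})$ in closed form. Krause and Senger~\cite{ks} use it to find
the exact range of even vanishing. The ranks of the odd groups and the $p$-Bockstein spectral sequence are
raised as further problems in~\cite{hls}. Our answer is less explicit than theirs, but it requires no reduction modulo
$v_1$, controls every page of that spectral sequence, and allows ramification.

\paragraph{Outline.}
Section~\ref{sec:envelope} gives a basis of $\Prism_{R/A}$ and Section~\ref{sec:operator} constructs $X$.
Section~\ref{sec:nygaard} proves compatibility with the Nygaard filtration and Section~\ref{sec:descent}
compatibility with descent. The results above are proved in Section~\ref{sec:periodicity}.

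\paragraph{Background.}
We use the basic theory of $\delta$-rings and prisms from~\cite{prisms} and of Breuil--Kisin twists
from~\cite{apc}. The other inputs are statements (c) and (d) above and the results of~\cite{akn-delta} listed in
Recollection~\ref{rec}.

\paragraph{Notation.}
For an element $\alpha$ of a $\delta$-ring $S$, we write $\tilde\alpha=(\alpha,\delta(\alpha),\ldots)$ for its image
under the ring map $S\to\bW(S)$. The Witt coordinates of $\tilde\alpha$ generate the $\delta$-ideal generated by
$\alpha$. Thus the free $\delta$-ring $S\{x\}$ is the polynomial ring on the coordinates $x_0,x_1,\ldots$ of
$\tilde x$. We grade it by giving $x_j$ weight $p^j$, and we put $x^{[a]}=\prod_jx_j^{a_j}$ when
$a=\sum_ja_jp^j$ in base $p$. A polynomial $Q\in S\{x\}$ can be evaluated at any Witt vector over an $S$-algebra.

The Witt vector with ghost components $(\rho,0,0,\ldots)$ has coordinates $c_j\gamma_{p^j}(\rho)$, where
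$\gamma_a$ denotes a divided power and $c_j\in\bZ_p^\times$. It identifies the divided power algebra
$\bZ_p\langle\rho\rangle$ with the coordinate ring of the kernel of $F\colon\bW\to\bW$; see~\cite[Sec.~3.4]{apc}.
We write $v_p$ for the $p$-adic valuation and $a_+=\max(a,0)$.

\section{The prismatic envelope}\label{sec:envelope}

In this section we describe the prismatic cohomology of $R$ relative to the Breuil--Kisin prism.

Let $A=W\llbracket z\rrbracket$ with $\delta(z)=0$ and maximal ideal $\fm=(p,z)$, and let $I$ be the kernel of the map
$A\to\Oscr_K$ sending $z$ to $\varpi$. Choose a basis $\sigma$ of $A\{1\}$. The isomorphism
$\varphi^*A\{1\}\iso I^{-1}A\{1\}$ of~\cite[Rem.~2.5.9]{apc} sends $\varphi^*\sigma$ to $d^{-1}\sigma$ for a
generator $d$ of $I$. Put $d_j=\varphi^j(d)$. The constant term of $d_j$ is $p$ times a unit, and
modulo $p$ the element $d_j$ is $z^{ep^j}$ times a unit.

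\begin{recollection}[Relative syntomic cohomology]\label{rec}
Let $A^m=W\llbracket z_0,\ldots,z_m\rrbracket$, with $\delta(z_j)=0$ and $z_j\mapsto\varpi$. We view it as an $A$-algebra
by $z=z_0$. There are cosimplicial $\delta$-rings
\[
B^m=\Prism_{\Oscr_K/A^m},\qquad\Prism^m=\Prism_{R/A^m},\qquad D^m=\Prism^m\otimes_{A^m,\varphi}A^m.
\]
Let $c\colon\Prism^m\to D^m$ be the map $\xi\mapsto\xi\otimes1$, and let $\psi\colon D^m\to\Prism^m$ be the
$A^m$-linear relative Frobenius, so that $\psi c=\varphi$.
\begin{enumerate}
\setlength\itemsep{.5em}
\item[(i)] By~\cite[Thm.~9.6]{akn-delta}, $B^m$ and $\Prism^m$ are the discrete, $d$-torsion free, derived
$(p,d)$-complete envelopes
\[
B^m=A^m\Big\{\frac{z_1-z_0}{d},\ldots,\frac{z_m-z_0}{d}\Big\}^\wedge,\qquad
\Prism^m=B^m\Big\{\frac{z^n}{d}\Big\}^\wedge.
\]
By~\cite[Prop.~3.13]{prisms}, $B^m$ is $(p,d)$-completely flat over $A$.
\item[(ii)] The Nygaard filtration on $D^m$ is $\N^{\geq i}D^m=\psi^{-1}(d^i\Prism^m)$. Indeed, it is defined by
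derived pullback from the Nygaard completion. By~\cite[Thm.~9.6]{akn-delta} that completion is the closure of $\psi(D^m)$
in $\Prism^m$, filtered by powers of $d$. As $d^i\Prism^m$ is open, $D^m$ surjects onto every Nygaard
quotient of the completion, so the pullback is the underived one.
\item[(iii)] By~\cite[Thm.~1.2, Cor.~1.3, Prop.~7.12]{akn-delta}, we have
$\bZ_p(i)(R)\we\Tot\bZ_p(i)(R/A^\bullet)$. After trivializing the twist by $\sigma^i$,
\[
\bZ_p(i)(R/A^m)\we\fib\big(\N^{\geq i}D^m\longrightarrow D^m\big),\qquad y\longmapsto y-c\big(\psi(y)/d^i\big).
\]
\end{enumerate}
We write $\Prism=\Prism^0$ and $D=D^0$. A subscript $k$ on these rings denotes reduction modulo $p^k$.
\end{recollection}

The ring $\Prism$ is the completion of the quotient of $A\{x\}$ by the equation $\tilde d\tilde x=[z^n]$ in Witt
vectors. For $j\geq1$, let $r_j\in A\{x\}$ be the $j$th coordinate of $\tilde d\tilde x$. It is homogeneous of
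weight $p^j$. So $\Escr=A\{x\}/(r_1,r_2,\ldots)$ is a graded ring, and $\Prism$ is the completion of $\Escr/(u-z^n)$,
where $u=dx$. The next lemma is a variant of the calculations with $q$-divided powers in~\cite[Sec.~12]{prisms}
and~\cite{alb}.

\begin{lemma}[The graded envelope]\label{lem:graded}
We have $\Escr/\fm=\bF_q[x_0,x_1,\ldots]/(x_0^p,x_1^p,\ldots)$. The weight $a$ part of $\Escr$ is free of rank one
over $A$. It is generated by $x^{[a]}$, and also by
\[
h_a=\frac{u^a}{\prod_{j\geq0}d_j^{\lfloor a/p^j\rfloor}}.
\]
In particular, $uh_a=t_ah_{a+1}$, where $t_a=d_0d_1\cdots d_{v_p(a+1)}$.
\end{lemma}

\begin{proof}
The image of $\tilde d$ in $\bW(\bF_q)$ is $p$ times a unit, and in characteristic $p$ we have
$p\tilde x=(0,x_0^p,x_1^p,\ldots)$. This gives the first claim. By Nakayama's lemma the weight $a$ part of $\Escr$ is
generated by $x^{[a]}$.

Give $A[d_0^{-1},d_1^{-1},\ldots][u]$ the $\delta$-structure with $\delta(u)=0$. The $\delta$-map from $A\{x\}$ sending $x$ to
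$h_1=u/d$ is graded and factors through $\Escr$. The $A$-span of the $h_a$ is a subring, generated by the $h_{p^j}$, and
\[
\delta(h_{p^j})=\frac{d^{p^{j+1}}-d_{j+1}}{p}\,h_{p^{j+1}}.
\]
The coefficient lies in $A$ and its constant term is a unit. Hence the image of $\Escr$ is $\bigoplus_aAh_a$. A
surjection from a cyclic module to a free module of rank one is an isomorphism.
\end{proof}

Set $\kappa=\lfloor n/e\rfloor+\lceil\log_pn\rceil+1$. The following is a form of the nilpotence of
$v_1$; compare~\cite{bcm} and~\cite[Thm.~1.8]{akn-kzpn}.

\begin{lemma}[Nilpotence]\label{lem:nilpotence}
We have $z^{p^{\kappa-1}}\in p\Prism$ and $z^{p^\kappa}\in pD$.
\end{lemma}

\begin{proof}
Let $N=\lfloor n/e\rfloor$. Clearing the denominator of $h_{p^N}$ shows that in $\Prism/p$ the element $z^{np^N}$ is a
multiple of $z^{e(N+1)p^N}$. Since $e(N+1)>n$ and $z$ lies in the Jacobson radical, $z^{np^N}=0$ in $\Prism/p$. This gives the
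first claim, and the second follows by applying $c$.
\end{proof}

\begin{notation}\label{not:w}
Until the proof of Theorem~\ref{thm:main}, fix $k\geq1$ and any $s\geq k+\kappa$, and put
\[
w=p^s,\qquad P=pw,\qquad\fb=(p,z^{p^\kappa})^k\subseteq A.
\]
By Lemma~\ref{lem:nilpotence}, $\fb$ kills $\Prism^m_k$ and $D^m_k$. Completions therefore play no role modulo $p^k$:
\[
\Prism_k=\Escr/(\fb,u-z^n),\qquad\Prism_k^m=\Prism_k\otimes_AB^m.
\]
Note that $d^w\in\fb$. Also $t_a\in\fb$ whenever $w$ divides $a+1$, because $d_j\in(p,z^{p^\kappa})$ for $j\geq\kappa$.
\end{notation}

\begin{lemma}\label{lem:binomial}
Let $\fa$ be an ideal containing $p$ in a commutative ring, and suppose that $\alpha^{p^\kappa}\in\fa$. Then
$\binom wl\alpha^l\in\fa^k$ for $1\leq l\leq w$, and so $(1+\alpha)^w\equiv1$ modulo $\fa^k$. In particular, this applies to
every $\alpha\in\fm$, with $\fa^k=\fb$.
\end{lemma}

\begin{proof}
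We have $v_p\binom wl=s-v_p(l)$ and $\alpha^l\in\fa^{\lfloor l/p^\kappa\rfloor}$, while
$\lfloor l/p^\kappa\rfloor\geq v_p(l)-\kappa$.
\end{proof}

For $m=j+na$ with $0\leq j<n$, put $b_m=z^jh_a$. Let $\F^m\subseteq\Prism_k$ be the $A$-span of all $z^jh_a$ with
$j\geq 0$ and $j+na\geq m$. This is an explicit form of the filtration coming from the $\varpi$-adic filtration on $R$;
compare~\cite[Sec.~10]{akn-delta} and the bases in~\cite[Sec.~3]{akn-kzpn}.

\begin{proposition}[A basis]\label{prop:basis}
The $b_m$ form a basis of $\Prism_k$ over $W/p^k$. The submodule $\F^m$ is spanned by the $b_{m'}$ with $m'\geq m$, and for
$b\geq0$ the submodule $\sum_{a<bw}Ah_a$ is spanned by the $b_{m'}$ with $m'<bnw$. All the rings $\Prism^m$ and $D^m$ are
$p$-torsion free and $p$-adically complete.
\end{proposition}

\begin{proof}
We rewrite elements using $A=\bigoplus_{j<n}Wz^j\oplus z^nA$ and $z^nh_a=t_ah_{a+1}$. This never decreases $j+na$, and it
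stops before $a$ reaches the next multiple of $w$, since the relevant $t_a$ lies in $\fb$. This proves all the spanning statements.

For any $a_0$, the ring $\Escr/(u-z^n,\,h_a:a\geq a_0)$ has a triangular presentation as an $A$-module, with $z^n$ on the diagonal.
It is thus free over $W$ on $b_0,\ldots,b_{na_0-1}$. Its reduction modulo $p^k$ is killed by a power of $\fm$, so it is a
quotient of $\Prism_k$. This proves linear independence.

It follows that $\Prism^m/p^k$ is flat over $\bZ/p^k$ for every $k$, so $\lim_k\Prism^m/p^k$ is $p$-torsion free. The derived
$p$-complete module $\Prism^m$ surjects onto this limit. The kernel is derived $p$-complete and vanishes modulo $p$, so it is
zero. Finally, $D^m$ is finite free over $\Prism^m$.
\end{proof}

\section{The periodicity operator}\label{sec:operator}

\begin{construction}[The ghost derivation]\label{const:derivation}
Let $S$ be a $p$-torsion free $\delta$-ring. Then $S\{x\}[1/p]$ is the polynomial ring over $S[1/p]$ on
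$x,\varphi(x),\varphi^2(x),\ldots$. Let $\partial$ be the partial derivative with respect to $x$ in these coordinates. It kills the
image of $\varphi$, so
\begin{equation}\label{eq:partial}
\partial(\delta(Q))=-Q^{p-1}\partial Q.
\end{equation}
Hence $\partial$ preserves $S\{x\}$. It lowers weights by $1$. The map $S\{x\}\to S\langle\rho\rangle$ given by evaluation at the Witt
vector with ghost components $(\rho,0,\ldots)$ intertwines $\partial$ with $\mathrm{d}/\mathrm{d}\rho$.
\end{construction}

The derivation $\partial$ does not preserve the relations defining $\Prism$. Its $w$th power does so modulo $\fb$.

\begin{lemma}\label{lem:linear}
Let $\alpha\in\fm$ and let $S_\alpha\subseteq A\{x\}$ be the $\delta$-$A$-subalgebra generated by $\alpha x$. Then $\partial^w$ is
$S_\alpha$-linear on $A\{x\}/\fb$.
\end{lemma}

\begin{proof}
By~\eqref{eq:partial} we have $\partial S_\alpha\subseteq\alpha S_\alpha$, and hence $\partial^lS_\alpha\subseteq\alpha^lS_\alpha$. For
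$Q'\in S_\alpha$, all terms with $l\geq1$ in the Leibniz formula
$\partial^w(Q'Q)=\sum_l\binom wl\partial^lQ'\,\partial^{w-l}Q$ vanish modulo $\fb$ by Lemma~\ref{lem:binomial}.
\end{proof}

\begin{definition}[The periodicity operator]
The elements $r_j$ and $u-z^n$ lie in $S_d$. So $\partial^w$ induces $A$-linear endomorphisms of $\Escr/\fb$ and of $\Prism_k$,
both denoted by $X$.
\end{definition}

\begin{proposition}\label{prop:X}
The operator $X$ kills $h_a$ for $a<w$ and sends $h_a$ to a unit multiple of $h_{a-w}$ for $a\geq w$. On $\Prism_k$ we have
$X(\F^{m+nw})=\F^m$ for $m\geq0$, and for $b\geq0$ we have
\[
\ker X^b=\sum_{a<bw}Ah_a,\qquad\Prism_k=\ker X^b\oplus\F^{bnw}.
\]
\end{proposition}

\begin{proof}
By homogeneity, $Xh_a$ is a multiple of $h_{a-w}$, or zero if $a<w$. By Lemma~\ref{lem:graded}, the evaluation map of
Construction~\ref{const:derivation} induces an isomorphism $\Escr/\fm\iso\bF_q\langle\rho\rangle$. There $X$ sends
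$\gamma_a(\rho)$ to $\gamma_{a-w}(\rho)$, so the multiple is a unit. The claim about $\F$ follows.

Thus $X^b$ is surjective on $\Escr/\fb$, with kernel spanned by the $h_a$ with $a<bw$. It commutes with $u-z^n$, so by the snake lemma
this kernel surjects onto the kernel of $X^b$ on $\Prism_k$. The splitting follows from Proposition~\ref{prop:basis}.
\end{proof}

\section{The Nygaard filtration}\label{sec:nygaard}

We have $D=\bigoplus_{j<p}z^jc(\Prism)$. For $a=pa'+a_0$ with $0\leq a_0<p$, put
\[
g_a=z^{na_0}c(h_{a'})\in D.
\]
The formula for $h_a$ gives $\psi(g_a)=d^ah_a$ and $z^ng_a\in Ag_{a+1}$. By Proposition~\ref{prop:basis}, $D$ is the $p$-completion of
the free $W$-module on the $z^jg_a$ with $j<n$, and the completed span of those with $a\geq i$ is an $A$-submodule for each $i$. With
respect to this basis and the $b_m$, the map $\psi$ is triangular with nonzero diagonal entries. In particular, it is injective.

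\begin{lemma}[Generators]\label{lem:generators}
For $i\geq0$, the $A$-module $\N^{\geq i}D/p^k$ is generated by the elements $d^{(i-a)_+}g_a$.
\end{lemma}

\begin{proof}
Let $M$ be the sum of $\sum_{a<i}Ad^{i-a}g_a$ and the completed span of the $z^jg_a$ with $j<n$ and $a\geq i$. Then
$M\subseteq\N^{\geq i}D$, and it suffices to prove equality. The quotient $D/M$ is filtered by quotients of $A/(z^n,d^{i-a})$ for
$a<i$, so its length over $W$ is at most $ni(i+1)/2$.

On the other hand, $\psi/d^j$ embeds $\N^{\geq j}D/\N^{\geq j+1}D$ in $\Prism/d=\bigoplus_aRh_a$, and the image contains $Rh_a$ for
$a\leq j$. So $D/\N^{\geq i}D$ has length at least $\sum_{j<i}n(j+1)=ni(i+1)/2$.
\end{proof}

\begin{lemma}\label{lem:injective}
For every $m$, the map $\N^{\geq i}D^m/p^k\to D^m_k\times\Prism^m_k$ sending $y$ to $(y,\psi(y)/d^i)$ is injective.
\end{lemma}

\begin{proof}
If $y=p^ky'$ and $\psi(y)=p^kd^i\beta$, then $\psi(y')=d^i\beta$ because $\Prism^m$ is $p$-torsion free. So $y'\in\N^{\geq i}D^m$.
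\end{proof}

\begin{definition}[The Nygaard correspondence]
Let $L_i\subseteq D_k\times\Prism_k$ be the image of $\N^{\geq i}D/p^k$. By Lemma~\ref{lem:generators}, it is the $A$-span of the pairs
$\big(d^{(i-a)_+}g_a,\,d^{(a-i)_+}h_a\big)$. Since $d^w\in\fb$, we have
\begin{equation}\label{eq:sandwich}
\sum_{a\geq i+w}Ag_a\times\sum_{a\leq i-w}Ah_a\;\subseteq\;L_i\;\subseteq\;\sum_{a>i-w}Ag_a\times\sum_{a<i+w}Ah_a.
\end{equation}
\end{definition}

On $D_k=\Prism_k\otimes_{A,\varphi}A$, the operator $X\otimes1$ sends $g_a$ to a unit multiple of $g_{a-P}$, just as $X^p$ sends $h_a$ to
a unit multiple of $h_{a-P}$. The key point is that the ratio of these units can be taken independent of $a$.

\begin{proposition}[Compatibility with the Nygaard filtration]\label{prop:nygaard}
There is a unit $\lambda\in W^\times$ such that $\big(\lambda^{-1}(X\otimes1),\,X^p\big)$ maps $L_{i+P}$ onto $L_i$ for all $i\geq0$.
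\end{proposition}

\begin{proof}
We first lift the $g_a$ to a free $\delta$-ring. Let $A\{y\}=A\{x\}\otimes_{A,\varphi}A$, mapping to $D$ by $y\mapsto c(x)$. The operator
$X\otimes1$ is induced by $\partial^w$ on $A\{y\}$. Write $\tilde d=[d]+V(\omega)$ in $\bW(A)$, so that $\omega_0=\delta(d)$, and put
\[
\bff=[z^n]-V(\omega\tilde y)\in\bW(A\{y\}).
\]
Its coordinates are a Witt vector version of the Nygaard generators of~\cite[Sec.~3]{akn-kzpn}. Under $\psi$ the vector $\bff$ maps to
\[
\tilde d\tilde x-V(\omega F\tilde x)=\tilde d\tilde x-V(\omega)\tilde x=[d]\tilde x.
\]
Let $Q\in A\{x\}$ be homogeneous of weight $a$, with image $\alpha h_a$ in $\Escr$. Then $\psi(Q(\bff))=d^aQ=\psi(\alpha g_a)$, so
$Q(\bff)=\alpha g_a$ in $D$. Hence $L_i$ is spanned by the pairs
\[
\ell_i(Q)=\big(d^{(i-a)_+}Q(\bff),\;d^{(a-i)_+}Q\big),
\]
and it is enough to take one $Q$ lifting a generator of $\Escr$ in each weight. We will find $\lambda\in W^\times$ such that
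\begin{equation}\label{eq:key}
\partial^w\big(Q(\bff)\big)\equiv\lambda\cdot(\partial^PQ)(\bff)\pmod{\fb}
\end{equation}
for all $Q$. Then the map in the statement sends $\ell_{i+P}(Q)$ to $\ell_i(\partial^PQ)$, and the proposition follows from
Proposition~\ref{prop:X}.

To prove~\eqref{eq:key}, write $\epsilon_l(Q)$ for the constant term of $\partial^lQ$, and write
$Q(\tilde x+\tilde x')=\sum Q'(\tilde x)Q''(\tilde x')$ for the coproduct given by Witt vector addition. The derivation $\partial$ is
translation invariant, as one sees in ghost coordinates. So $\partial^lQ=\sum Q'\epsilon_l(Q'')$. Replacing $y$ by $y+y'$ replaces $\bff$ by
$\bff+\bff'$, where $\bff'=V(-\omega\tilde y')$. Therefore
\[
\partial^w\big(Q(\bff)\big)=\sum Q'(\bff)\,\epsilon'(Q''),\qquad(\partial^PQ)(\bff)=\sum Q'(\bff)\,\epsilon_P(Q''),
\]
where $\epsilon'(Q)=\epsilon_w(Q(\bff'))$. It remains to compare the $A$-linear functionals $\epsilon',\epsilon_P\colon A\{x\}\to A/\fb$.

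Both vanish outside weight $P$. For $\epsilon'$ this holds because $\bff'_0=0$ and $\bff'_j$ has weight $p^{j-1}$ in $A\{y'\}$.
Both also vanish on the ideal $(r_1,r_2,\ldots)$. For $\epsilon_P$ this follows from Lemma~\ref{lem:linear}, since $r_j\in S_d$ has constant
term zero. For $\epsilon'$, note that $r_j(\bff')$ is a coordinate of
\[
\tilde d\,\bff'=V\big(-\omega\cdot\widetilde{d_1y'}\big).
\]
It therefore lies in the $\delta$-subalgebra generated by $d_1y'$ and has constant term zero, so Lemma~\ref{lem:linear} applies with
$\alpha=d_1$.

Thus both functionals factor through the weight $P$ part of $\Escr$, which is generated by $x_{s+1}$. We compute their values by
evaluating at the Witt vector with ghost components $(\rho,0,\ldots)$. Its product with $-\omega$ has ghost components
$(-\delta(d)\rho,0,\ldots)$, so
\[
\epsilon_P(x_{s+1})=c_{s+1},\qquad\epsilon'(x_{s+1})=c_s\,(-\delta(d))^w.
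\]
Now $\delta(d)$ is a unit of $A$. By Lemma~\ref{lem:binomial}, its $w$th power is congruent modulo $\fb$ to an element of $W^\times$. So
$\epsilon'=\lambda\epsilon_P$ for some $\lambda\in W^\times$, which proves~\eqref{eq:key}.
\end{proof}

\section{Descent}\label{sec:descent}

In this section we express the descent condition by a single operator $\nabla$ commuting with $X$. Such an operator appears on the
Frobenius-twisted side in~\cite{akn-kzpn}. Modulo $d$ it is the Sen operator; see~\cite[Sec.~3.5]{apc} and~\cite{min-wang}. We include
proofs of the properties that we need.

Write $B=B^1$, and let $\eta$ denote the coface maps $A\to B$ and $\Prism\to\Prism^1$ which send $z$ to $z_1$. Put
\[
T=\frac{z_1-z_0}{d},\qquad v=\frac{\eta(d)}{d},\qquad\eta(\sigma)=\tau\sigma.
\]
The elements $v$ and $\tau$ are units of $B$ which map to $1$ under the augmentation $B\to A$. The ring $B$ is the completion of the quotient
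of $A\{T\}$ by
\begin{equation}\label{eq:B}
\tilde d\,\tilde T=[z+dT]-[z].
\end{equation}
Modulo $d$ this reads $V(\omega F\tilde T)=0$, that is, $F\tilde T=0$. So $B/d=\Oscr_K\langle T\rangle^\wedge_p$, and $T^{[l]}$ maps to a unit
multiple of $\gamma_l(T)$. By flatness, $B$ is the $\fm$-adic completion of the free $A$-module on the $T^{[l]}$. Note that
$\eta(\fm)B=\fm B$. The pair $(A,B)$ is a complete Hopf algebroid, with $B^2=B\widehat\otimes_AB$ and coproduct
$T\mapsto T\otimes1+v\otimes T$.

\begin{definition}[The connection]
Let $\theta\colon B\to A$ be the coefficient of $T=T^{[1]}$. For $i\in\bZ$, the descent datum of $\Prism\{i\}$ makes $\Prism_k$ a comodule with
coaction $\nu=\tau^i\eta\colon\Prism_k\to\Prism_k\otimes_AB$. We define a $W$-linear operator and its kernel by
\[
\nabla=(\id\otimes\theta)\circ\nu\colon\Prism_k\to\Prism_k,\qquad\Pscr=\ker\nabla.
\]
\end{definition}

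\begin{proposition}[Compatibility with descent]\label{prop:nabla}\leavevmode
\begin{enumerate}
\item[{\em (i)}] The operator $\nabla$ commutes with $X$ and depends only on $i$ modulo $w$.
\item[{\em (ii)}] We have $\nabla(\F^m)\subseteq\F^{m-1}$ for $m\geq1$.
\item[{\em (iii)}] An element $\xi\in\Prism_k$ lies in $\Pscr$ if and only if $\nu(\xi)=\xi\otimes1$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\alpha$ is in the augmentation ideal of $B$, then $\alpha^p\in\fm B$, because $B/\fm=\bF_q\langle T\rangle$. So
$\alpha^{p^\kappa}\in p\Prism^1$ by Lemma~\ref{lem:nilpotence}. Lemma~\ref{lem:binomial} now gives $v^w=\tau^w=1$ in $\Prism^1_k$. In particular,
$\nu$ depends only on $i$ modulo $w$. Dividing $z_1^n$ by $\eta(d)$ gives
\begin{equation}\label{eq:etax}
\eta(x)=v^{-1}\Big(x+T\sum_{l<n}z_0^lz_1^{n-1-l}\Big).
\end{equation}
The same formula lifts $\eta$ to a $\delta$-map $A\{x\}\to B\{x\}$. This lift satisfies $\partial\eta=v^{-1}\eta\partial$, since the two sides
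are derivations which agree on $x$ and vanish on $A$ and on $\varphi^j(x)$ for $j\geq1$. Hence $\partial^w\eta=v^{-w}\eta\partial^w$, and so
$(X\otimes\id_B)\nu=\nu X$. This proves (i).

For (ii), we first claim that $\theta(Q)\in z^{(m-1)_+}A$ if $Q\in A\{T\}$ is homogeneous of weight $m$. By Lemma~\ref{lem:graded} we can
write $Q=\alpha T^{[m]}+\sum_jQ_j\,r_j(\tilde T)$ with $Q_j$ of weight $m-p^j$. By~\eqref{eq:B}, the image of $r_j(\tilde T)$ in $B$ is a
homogeneous polynomial of degree $p^j$ in $z$ and $dT$ which is divisible by $z$. The claim follows by induction on $m$.

Now let $\F^m\Prism^1_k$ be the $A$-span of the products $z^jQh_a$, where $Q\in A\{T\}$ has weight $l$ and $j+l+na\geq m$. This is a
multiplicative filtration with $\F^0\Prism^1_k=\Prism^1_k$. By the claim, $\id\otimes\theta$ maps $\F^m\Prism^1_k$ into $\F^{m-1}$. So it suffices
to show that $\eta$ is filtered. We have $z_1=z+dT\in\F^1\Prism^1_k$. The Witt vectors whose $j$th coordinate lies in $\F^{np^j}\Prism^1_k$ for
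all $j$ form an ideal. This ideal contains $\tilde x$ and each $\tilde T\,[z_0^lz_1^{n-1-l}]$, so it contains $\eta(\tilde x)$ by~\eqref{eq:etax}.
As $h_a$ is a polynomial of weight $a$ in $\tilde x$, we get $\eta(h_a)\in\F^{na}\Prism^1_k$.

For (iii), one direction holds because $\theta(1)=0$. For the other, let $\Theta\colon B\to B$ be the coproduct followed by $\id\otimes\theta$.
It is $A$-linear, and coassociativity gives $(\id\otimes\Theta)\nu=\nu\nabla$. Modulo $d$, the functional $\theta$ is the derivative at $T=0$, so
$\Theta=v\,\mathrm{d}/\mathrm{d}T$. Thus the sequence
\[
0\to M\to M\otimes_AB\xrightarrow{\id\otimes\Theta}M\otimes_AB\to0
\]
is exact for $M=\bF_q$. By flatness and d\'evissage it is exact for every union of $A$-modules of finite length, and in particular for
$M=\Prism_k$. If $\nabla\xi=0$, it follows that $\nu(\xi)=\xi'\otimes1$ for some $\xi'$. Applying the augmentation gives $\xi'=\xi$.
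\end{proof}

\begin{corollary}\label{cor:K}
For $i\geq1$ there is an isomorphism
\[
\K_{2i-1}(R)[p^k]\iso\{\xi\in\Pscr:(c(\xi),\xi)\in L_i\}.
\]
\end{corollary}

\begin{proof}
By statement (c) of the introduction, the left side is $\H^0(\bZ_p(i)(R)/p^k)$. The complexes $\bZ_p(i)(R/A^m)/p^k$ lie in cohomological degrees
$0$ and $1$ by Proposition~\ref{prop:basis}. So by Recollection~\ref{rec} this group consists of those $y\in\N^{\geq i}D/p^k$ which
are equalized by the two twisted coface maps and satisfy $y=c(\xi)$ in $D_k$, where $\xi=\psi(y)/d^i$. By Lemma~\ref{lem:injective} for $m=0$,
giving such a $y$ is the same as giving the pair $(c(\xi),\xi)\in L_i$. By the same lemma for $m=1$ and the naturality of $c$, the element $y$ is equalized if and only if
$\xi$ is. Now apply Proposition~\ref{prop:nabla}(iii).
\end{proof}

\begin{construction}[The recurrence]\label{const:pencil}
Let $C=\ker X$, a free $W/p^k$-module with basis $b_0,\ldots,b_{nw-1}$. Let $\mathrm{pr}\colon\Prism_k\to C$ be the projection along $\F^{nw}$,
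and let $Y\colon\Prism_k\to\F^{nw}$ be the inverse of the restriction of $X$. By Proposition~\ref{prop:X}, $Y(\F^m)=\F^{m+nw}$, and every
$\xi\in\Prism_k$ is uniquely a finite sum $\sum_{b\geq 0}Y^b\xi_b$ with $\xi_b=\mathrm{pr}(X^b\xi)\in C$. In these coordinates $X$ is the shift, and
$\F^{bnw}$ consists of the sequences vanishing in positions below $b$. Define endomorphisms of $C$ by
\[
\nabla_0=\nabla|_C,\qquad\nabla_1=\mathrm{pr}\circ\nabla\circ Y|_C.
\]
Since $\nabla$ commutes with $X$ and maps $\F^{2nw}$ into $\F^{nw}$, we have
\begin{equation}\label{eq:recurrence}
(\nabla\xi)_b=\nabla_0\xi_b+\nabla_1\xi_{b+1}.
\end{equation}
By Proposition~\ref{prop:nabla}(ii), the image of $\nabla_1$ lies in $\mathrm{pr}(\F^{nw-1})=(W/p^k)b_{nw-1}$, which has length $k$.
\end{construction}

The second part of the next lemma is the usual controllability argument for linear systems. It is the source of the explicit threshold.

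\begin{lemma}\label{lem:control}\leavevmode
\begin{enumerate}
\item[{\em (i)}] If $\xi\in\F^{2nw}$ and $X\xi\in\Pscr$, then $\xi\in\Pscr$. In particular, $\Pscr\cap\F^{nw}\subseteq X^b\Pscr$ for all $b\geq0$.
\item[{\em (ii)}] For $b\geq1$ we have $\Pscr=(\Pscr\cap\ker X^{b+k})+(\Pscr\cap\F^{bnw})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $\nabla\xi$ lies in $\F^{nw}\cap\ker X=0$. So $Y$ preserves $\Pscr\cap\F^{nw}$, which gives the second assertion.

For (ii), let $V_l=\{\zeta_0:\zeta\in\Pscr\cap\ker X^l\}\subseteq C$. This is an increasing chain with $V_0=0$, and
$V_{l+1}=\nabla_0^{-1}(\nabla_1V_l)$ by~\eqref{eq:recurrence}. The modules $\nabla_1V_l$ form an increasing chain in a module of length $k$,
and each determines the next. So they are constant for $l\geq k$, and the $V_l$ are constant for $l\geq k+1$.

Given $\xi\in\Pscr$, we have $X^{b-1}\xi\in\Pscr$, so $\xi_{b-1}\in V_{k+1}$. Choose $\zeta\in\Pscr\cap\ker X^{k+1}$ with $\zeta_0=\xi_{b-1}$.
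Then $\xi'=(\xi_0,\ldots,\xi_{b-2},\zeta_0,\ldots,\zeta_k,0,\ldots)$ lies in $\Pscr\cap\ker X^{b+k}$, and $\xi-\xi'\in\F^{bnw}$.
\end{proof}

\section{The periodicity theorem}\label{sec:periodicity}

\subsection{The index calculation}

Call a map $g$ of abelian groups \emph{Fredholm} if its kernel and cokernel are finite, and define its index by
$\chi(g)=|\ker g|/|\coker g|$. The index is multiplicative under composition. It does not change when a map with finite image is added to $g$,
as one sees by restricting to the kernel of that map. By Lemma~\ref{lem:control}(i), $X$ is a Fredholm endomorphism of $\Pscr$. We write
$\chi(X|\Pscr)$ for its index.

\begin{proposition}\label{prop:index}
If $i\geq(k+3)P$, then
\[
\big|\K_{2(i+P)-1}(R)[p^k]\big|=\big|\K_{2i-1}(R)[p^k]\big|\cdot\chi(X|\Pscr)^{p-1}.
\]
\end{proposition}

\begin{proof}
The weights $i$ and $i+P$ give the same module $\Pscr$. Put
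\[
\Nscr_i=\{(\xi',\xi)\in\Pscr\times\Pscr:(c(\xi'),\xi)\in L_i\},
\]
with projections $\pi_i(\xi',\xi)=\xi'$ and $\pi_i'(\xi',\xi)=\xi$. By Corollary~\ref{cor:K}, $\K_{2i-1}(R)[p^k]\iso\ker(\pi_i-\pi_i')$.

We first identify the order of this kernel with an index. Let $b=\lceil(i+w)/P\rceil$. Then $c(\F^{bnw})\subseteq\sum_{a\geq i+w}Ag_a$. Also
\[
(b+k+1)w<\frac{i+w}{p}+(k+2)w\leq i,
\]
so $\ker X^{b+k}\subseteq\sum_{a\leq i-w}Ah_a$. By~\eqref{eq:sandwich},
\begin{equation}\label{eq:contains}
(\Pscr\cap\F^{bnw})\times(\Pscr\cap\ker X^{b+k})\subseteq\Nscr_i,
\end{equation}
and $\pi_i'$ has finite image. Hence $\pi_i$ is Fredholm. Moreover, $\pi_i-\pi_i'$ is surjective by~\eqref{eq:contains} and
Lemma~\ref{lem:control}(ii). Therefore
\begin{equation}\label{eq:order}
\big|\K_{2i-1}(R)[p^k]\big|=\chi(\pi_i-\pi_i')=\chi(\pi_i).
\end{equation}
The same holds with $i+P$ in place of $i$.

We now compare the two weights. Let $\lambda'=\varphi^{-1}(\lambda^{-1})\in W^\times$, so that $\lambda^{-1}(X\otimes1)c=c\,\lambda'X$. By
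Proposition~\ref{prop:nygaard} there is a map
\[
S\colon\Nscr_{i+P}\to\Nscr_i,\qquad S(\xi',\xi)=(\lambda'X\xi',X^p\xi).
\]
We claim that the square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\Nscr_{i+P}&\xrightarrow{\;\pi'_{i+P}\;}&\Pscr\\[2pt]
{\scriptstyle S}\big\downarrow\phantom{\scriptstyle S}&&\phantom{\scriptstyle X^p}\big\downarrow{\scriptstyle X^p}\\[2pt]
\Nscr_i&\xrightarrow{\;\;\;\pi'_i\;\;\;}&\Pscr
\end{array}
\end{equation}
is cartesian. Since $i+P-w\geq2P$, the inclusion~\eqref{eq:sandwich} shows that the first coordinate of any element of $L_{i+P}$ lies in
\[
\sum_{a\geq2P}Ag_a=\bigoplus_{j<p}z^jc(\F^{2nw}).
\]
As $X$ is injective on $\F^{2nw}$, the map from $\Nscr_{i+P}$ to the fiber product is injective.

For surjectivity, take $(\zeta',\zeta)\in\Nscr_i$ and $\xi\in\Pscr$ with $X^p\xi=\zeta$. By Proposition~\ref{prop:nygaard} there is a pair
$(\alpha,\beta)\in L_{i+P}$ with $\lambda^{-1}(X\otimes1)\alpha=c(\zeta')$ and $X^p\beta=\zeta$. Since $0\times\ker X^p\subseteq L_{i+P}$
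by~\eqref{eq:sandwich}, we may assume that $\beta=\xi$. Write $\alpha=\sum_{j<p}z^jc(\alpha_j)$ with $\alpha_j\in\F^{2nw}$. For $j>0$ we get
$X\alpha_j=0$, so $\alpha_j=0$. For $j=0$ we get $\lambda'X\alpha_0=\zeta'\in\Pscr$, so $\alpha_0\in\Pscr$ by Lemma~\ref{lem:control}(i). Thus
$(\alpha_0,\xi)\in\Nscr_{i+P}$ is the required element, and the claim is proved.

Since~\eqref{eq:square} is cartesian, it induces an isomorphism on vertical kernels and an injection on vertical cokernels. The injection is also
surjective. Indeed, $\Pscr=\pi_i'(\Nscr_i)+X^p\Pscr$ by~\eqref{eq:contains} and the two parts of Lemma~\ref{lem:control}. So $S$ is Fredholm and
$\chi(S)=\chi(X|\Pscr)^p$. Finally, the identity $\pi_iS=\lambda'X\pi_{i+P}$ gives
\[
\chi(\pi_i)\,\chi(X|\Pscr)^p=\chi(X|\Pscr)\,\chi(\pi_{i+P}).
\]
Together with~\eqref{eq:order}, this proves the proposition.
\end{proof}

The ring $(W/p^k)(\!(X)\!)$ is Artinian and local with maximal ideal $(p)$, so matrices over it have Smith normal forms.

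\begin{lemma}\label{lem:smith}
If $\nabla_0+X\nabla_1$ has elementary divisors $p^{a_l}$ over $(W/p^k)(\!(X)\!)$, with $0\leq a_l\leq k$, then
$\chi(X|\Pscr)=q^{\sum_la_l}$.
\end{lemma}

\begin{proof}
The functor $\mathrm{Hom}(-,W/p^k)$ is exact on $W/p^k$-modules. By~\eqref{eq:recurrence}, it takes $\Pscr$ to the cokernel $M$ of the transpose of
$\nabla_0+X\nabla_1$ over $(W/p^k)\llbracket X\rrbracket$. So $\chi(X|\Pscr)=|M/XM|/|M[X]|$. For any finitely generated module $M$, this ratio is
$q$ raised to the length of $M[1/X]$. Indeed, both quantities are multiplicative in short exact sequences, and they agree for $M=\bF_q$ and
$M=\bF_q\llbracket X\rrbracket$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $n\geq2$, then $\chi(X|\Pscr)\geq q^{w/p}$.
\end{lemma}

\begin{proof}
The operator $\nabla$ descends to $\Prism_k/\fm=\bigoplus_a\bF_qh_a$. Modulo $\fm$ we have $F\tilde x=0$, and the second term in~\eqref{eq:etax}
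contributes nothing to $\eta(\tilde x)$ because $n\geq2$. So $\eta(\tilde x)=\tilde v^{-1}\tilde x=[v^{-1}]\tilde x$, and $\eta(h_a)=v^{-a}h_a$.
The natural isomorphism $A\{1\}/I\iso I/I^2$ of~\cite[Rem.~2.5.7]{apc} shows that $\tau\equiv v$ modulo $\fm$. Thus
$\nabla h_a\equiv(i-a)\theta(v)h_a$ modulo $\fm$, which vanishes when $a\equiv i$ modulo $p$.

The finite module $\ker X^b$ is stable under $\nabla$ and surjects onto $\bigoplus_{a<bw}\bF_qh_a$. Hence the cokernel of $\nabla$ on it has order at
least $q^{bw/p}$, and so does the kernel $\Pscr\cap\ker X^b$. On the other hand,
$|\Pscr\cap\ker X^b|=\chi(X|\Pscr)^b\,|\Pscr/X^b\Pscr|$, and the last factor is bounded by Lemma~\ref{lem:control}(i). Let $b\to\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s=k+\kappa$, so that $P=p^{s+1}$ is the number in the statement, and define $\Gamma_i$ by the formula in (2). It depends only on $i$ modulo
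$P$ by Proposition~\ref{prop:nabla}(i).

For $1\leq j\leq k$, the same $s$ is allowed in Notation~\ref{not:w} with $j$ in place of $k$. The resulting matrices $\nabla_0,\nabla_1$ are the
reductions modulo $p^j$ of those for $k$. So Proposition~\ref{prop:index} and Lemma~\ref{lem:smith} give, for $i\geq(k+3)P$,
\[
\big|\K_{2(i+P)-1}(R)[p^j]\big|=\big|\K_{2i-1}(R)[p^j]\big|\cdot q^{(p-1)\sum_l\min(a_l,j)}
=\big|(\K_{2i-1}(R)\oplus\Gamma_i)[p^j]\big|.
\]
For a finite abelian group $G$, the orders of $G[p^j]$ for $j\leq k$ determine $G/p^k$ up to isomorphism. As $p^k\Gamma_i=0$, this proves (1).
Part (3) follows from Lemma~\ref{lem:lower} with $j=1$, since $w/p=P/p^2$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:finite} and~\ref{cor:rational}]
Compute $\K_{2i-1}(R)$ for $i<(k+5)P$ by the algorithm of~\cite{akn-kzpn}. Comparing the weights $i$ and $i+P$ for $(k+3)P\leq i<(k+4)P$ gives
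every $\Gamma_i$, by cancellation for finite abelian groups. For these $i$ and all $l\geq0$ we then have
\[
\K_{2(i+lP)-1}(R)/p^k\iso\K_{2i-1}(R)/p^k\oplus\Gamma_i^{\oplus l}.
\]
The even groups vanish beyond an explicit bound, and the same algorithm computes the others. This proves Corollary~\ref{cor:finite}.

For large $i$, even vanishing shows that $\K_{2i-1}(R;\bZ/p^k)$ and $\K_{2i}(R;\bZ/p^k)$ both have the order of $\K_{2i-1}(R)/p^k$. So the
coefficients of the series in Corollary~\ref{cor:rational} are eventually affine functions of $r$ on each class modulo $2P$. If $n\geq2$, the slopes are
positive by Theorem~\ref{thm:main}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The number $m_j(i)$ is the multiplicity of $\bZ/p^j$ in $\K_{2i-1}(R)/p^{j+1}$. Apply Theorem~\ref{thm:main} with $k=j+1$, and let $\mu_j(i)$ be
the multiplicity of $\bZ/p^j$ in $\Gamma_i$ divided by $P$. Similarly, take $k=1$ and let $\mu(i)=(\dim_{\bF_p}\Gamma_i)/P$. These functions have
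$p$-power periods, so they extend to locally constant functions on $\bZ_p$. The periodicity statements and the lower bound on $\mu$ follow from
the theorem.

For large $i$ the $p$-primary part of $\K_{2i-1}(R)$ has order $p^{f(n-1)i}$, so
\[
0\leq m(i)-\sum_{j\leq J}m_j(i)\leq\frac{f(n-1)i}{J}
\]
for every $J\geq1$. Divide by $i$ and let $i\to\infty$ with $i\to\alpha$ in $\bZ_p$. This gives
$0\leq\mu(\alpha)-\sum_{j\leq J}\mu_j(\alpha)\leq f(n-1)/J$. Letting $J\to\infty$ shows that $\sum_j\mu_j=\mu$.
\end{proof}

\end{document}
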